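# Ground States of Quantum Ferromagnets in Arbitrary Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a classical randomized polynomial-time algorithm for the ground-state energy of the ferromagnetic transverse-field Ising model, to inverse-polynomial additive error, on any graph and with longitudinal fields of arbitrary signs. No spectral gap is assumed, and the Ising energy may be replaced by any submodular function. Earlier algorithms required the fields to share a sign, and without that restriction the partition function is #BIS-hard to approximate. We deduce a BPP versus StoqMA dichotomy for diagonal interactions. We also solve the ground-energy problem for the ferromagnetic quantum Potts model.

The proof adapts the transport flows and local Poincaré inequalities of Chen, Feng, Ju, Miao, Yin and Zhang. For monotone systems, we show that one flow, a translation in imaginary time, controls the whole spectrum of the Glauber dynamics.

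## 1 Introduction

Estimating the ground-state energy of a many-body Hamiltonian is the quantum counterpart of combinatorial optimization. For Hamiltonians without a sign problem, the standard classical method is to rewrite the system as a spin model in imaginary time and run a Markov chain on it. Few families are known for which this method provably runs in polynomial time.

The basic example is the transverse-field Ising model. We consider, more generally, the $n$-qubit Hamiltonians

$$H=\sum_{x\in\{0,1\}^n}U(x)\,|x\rangle\langle x|-\sum_{v=1}^n g_vX_v,\qquad g_v\ge0. \tag{1}$$

Write $E_0$ for the least eigenvalue of $H$. We call $H$ *$K$-bounded* if all $g_v\le K$ and flipping one bit changes $U$ by at most $K$. We call $H$ *submodular* if

$$U(x\vee y)+U(x\wedge y)\le U(x)+U(y)\qquad\text{for all }x,y.$$

The Ising ferromagnet $U=-\sum J_{uv}Z_uZ_v-\sum h_vZ_v$, with $J_{uv}\ge0$, is submodular for all fields $h_v\in\mathbb R$. Arbitrary one-qubit terms add no generality: their $Z$ parts are absorbed into $U$, and rotations about the $Z$ axis turn the rest into $-g_vX_v$.

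Building on the Ising algorithm of Jerrum and Sinclair [JS93], Bravyi proved the following.

**Theorem 1** (Bravyi [Bra15]). *For a $K$-bounded Ising ferromagnet with all $h_v=0$, a randomized algorithm estimates $E_0$ within $\varepsilon$ in time $\mathrm{poly}(n,K/\varepsilon)$.*

A ghost spin extends this to fields of a common sign. Polynomial-time algorithms are also known for XY ferromagnets [BG17], and recently for the EPR model and bipartite Quantum Max-Cut [CL26]. In the other direction, the problem is StoqMA-complete for general Ising couplings [BH17], and even for antiferromagnetic ones [PM17].

These results leave open the ferromagnet with fields of mixed signs. At $g=0$ this is the minimum $s$–$t$ cut problem, and the general case of (1) is submodular minimization, which is tractable [GLS81]. For $g\neq0$, to our knowledge, no polynomial-time algorithm was known, classical or quantum.

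There is a concrete obstacle. Theorem 1 is proved by approximating $\operatorname{tr}e^{-\beta H}$. With mixed signs, that task is #BIS-hard already at $g=0$ [GJ07], and whether #BIS admits an FPRAS is a long-standing question [DGGJ04].

We show that the ground state avoids this obstacle.

**Theorem 2.** *Let $H$ be a $K$-bounded submodular Hamiltonian, with $U$ given by a value oracle, and let $0<\varepsilon\le K$. In time $\mathrm{poly}(n,K/\varepsilon)$, a classical randomized algorithm can do each of the following.*

1. *Output $\widehat E$ such that $|\widehat E-E_0|\le\varepsilon$ with probability at least $3/4$.*
2. *Output a random string whose law $p$ is such that the state $\sum_x\sqrt{p(x)}\,|x\rangle$ has energy at most $E_0+\varepsilon$.*

If $H$ has a unique ground state and gap $\Delta$, the state in part 2 has squared overlap at least $1-\varepsilon/\Delta$ with it. The algorithm then simulates a computational-basis measurement of the ground state within total variation distance $\sqrt{\varepsilon/\Delta}$.

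Theorem 2 completes a classification that parallels the one for Boolean valued constraints [CCJK06]. Fix a finite set $\mathcal F$ of rational-valued functions of Boolean variables. Let $\mathrm{LH}(\mathcal F)$ be the local Hamiltonian problem for nonnegative combinations of members of $\mathcal F$, applied as diagonal operators to tuples of distinct qubits, plus arbitrary one-qubit terms. As usual, the weights and the inverse promise gap are polynomially bounded.

**Corollary 3.** *If every member of $\mathcal F$ is submodular, then $\mathrm{LH}(\mathcal F)$ is in promise-BPP. Otherwise it is StoqMA-complete.*

Hard monotone constraints are also allowed.

**Corollary 4.** *Part 1 of Theorem 2 also holds when the configurations in (1) are restricted to the down-sets of a given partial order on $[n]$, with $U$ defined, submodular and $K$-bounded on that lattice.*

This covers multilevel systems with hopping between consecutive levels. After complementing one side, it also covers the Rydberg blockade (PXP) model on any bipartite graph with arbitrary detunings. A second application, to the quantum Potts ferromagnet, appears as Theorem 16 in Section 5.

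The method comes from the analysis of the Jerrum–Sinclair chain in [CFJ+25]. Its idea is to route flow only between two nearby distributions, along a local coupling. This proves an inequality about one-coordinate conditional expectations, which is then lifted to a spectral gap. We add two ingredients, outlined in Section 2.

- **A local-to-global theorem without pinnings.** The lifting in [CFJ+25] needs the local inequality under every pinning. For monotone systems, a first-power version of the inequality suffices with no pinning at all.
- **A transport flow given by a symmetry.** We impose opposite boundary conditions in imaginary time and add a very weak field that grows with time. A shift by one time step then moves the distribution strictly upward. The shift is carried out with low congestion by sliding one repeated time slice through the system.

## 2 Technical Results and Proof Outline

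Let $\Lambda$ be a set of size $N$. Let $\mu$ be a positive distribution on $\{0,1\}^\Lambda$ that is *log-supermodular*, meaning $\mu(\xi\vee\xi')\mu(\xi\wedge\xi')\ge\mu(\xi)\mu(\xi')$. Throughout, "increasing" means nondecreasing, and $M(\xi)=|\xi|$ is the number of ones.

The Glauber dynamics $P$ resamples a uniformly random coordinate from its conditional law. An edge $\{\xi,\xi'\}$ of the cube has capacity

$$c(\xi,\xi')=\mu(\xi)P(\xi,\xi')=\frac1N\cdot\frac{\mu(\xi)\mu(\xi')}{\mu(\xi)+\mu(\xi')}\ \ge\ \frac{\min\{\mu(\xi),\mu(\xi')\}}{2N}. \tag{2}$$

The Dirichlet form is

$$\mathcal E(f,h)=\langle f,(I-P)h\rangle_\mu=\sum_{\{\xi,\xi'\}}c(\xi,\xi')\,(f(\xi')-f(\xi))(h(\xi')-h(\xi)).$$

We use three standard facts [FKG71, LP17].

- Increasing functions have nonnegative covariance under $\mu$ (the FKG inequality).
- $P$ maps increasing functions to increasing functions.
- $P$ is reversible and positive semidefinite. If its spectral gap is $\gamma$, then $\gamma^{-1}\log\frac1{\zeta\mu(\xi)}$ steps from $\xi$ bring it within total variation distance $\zeta$ of $\mu$.

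### 2.1 Rapid mixing via a monotone local inequality

**Definition 5.** The chain $P$ satisfies the *monotone local Poincaré inequality* with constant $\alpha>0$ if, for every increasing $f$,

$$\alpha\sum_{i\in\Lambda}\mu(\xi_i=0)\,\mu(\xi_i=1)\Big(\mathbb E[f\mid\xi_i=1]-\mathbb E[f\mid\xi_i=0]\Big)\le\sum_{\{\xi,\xi'\}}c(\xi,\xi')\,|f(\xi')-f(\xi)|.$$

Squaring the differences on both sides gives the local Poincaré inequality of [CFJ+25]. For increasing $f$, the unsquared inequality reads

$$\alpha\operatorname{Cov}(f,M)\le\mathcal E(f,M). \tag{3}$$

**Theorem 6.** *If $P$ satisfies the monotone local Poincaré inequality with constant $\alpha$, then its spectral gap is at least $\alpha$.*

### 2.2 The local inequality via transport flow

Following [CFJ+25], a *transport flow* from $\nu^-$ to $\nu^+$ is a random path in the cube whose first point has law $\nu^-$ and whose last point has law $\nu^+$. We say it has *congestion* $\kappa$ if the expected number of traversals of each edge is at most $\kappa$ times its capacity.

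**Definition 7.** For $\eta>0$, the pair $(\nu^-,\nu^+)$ is an *$\eta$-bracket* of $\mu$ if

$$\nu^-=\mu(\,\cdot\mid\mathcal D),\qquad \nu^+\propto\mu\cdot e^{\eta M}\mathbf 1_{\mathcal I}$$

for a nonempty decreasing event $\mathcal D$ and a nonempty increasing event $\mathcal I$.

**Theorem 8.** *Suppose some $\eta$-bracket of $\mu$ admits a transport flow of congestion $\kappa$. Then the monotone local Poincaré inequality holds with $\alpha=\eta e^{-\eta N}/\kappa$.*

Theorems 6 and 8 are proved in Section 3.

### 2.3 Application to submodular Hamiltonians

Rescale so that $K=1$ and shift so that $U(\mathbf 0)=0$; then $|U|\le n$. Assume for now that all $g_v>0$. Fix $\delta,\eta>0$ and an integer $L$ with

$$\delta n\le0.01,\qquad \eta nL\le0.01,\qquad L\ge100n. \tag{4}$$

A *history* is a sequence $\sigma=(\sigma_1,\dots,\sigma_L)$ of *slices* in $\{0,1\}^n$, with the convention $\sigma_0=\mathbf 0$ and $\sigma_{L+1}=\mathbf 1$. Thus $N=nL$. Put $A(x,y)=\prod_{v:x_v\ne y_v}\delta g_v$ and

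$$w(\sigma)=\prod_{t=0}^LA(\sigma_t,\sigma_{t+1})\cdot\exp\Big(-\delta\sum_{t=1}^LU(\sigma_t)+\eta\sum_{t=1}^Lt\,|\sigma_t|\Big). \tag{5}$$

Let $Z=\sum_\sigma w(\sigma)$ and $\mu=w/Z$. This is the Suzuki–Trotter representation [Suz76], with opposite ends and an added *drift* term $\eta\sum_t t|\sigma_t|$. It is log-supermodular because $U$ is submodular and $\delta g_v\le1$.

**The construction of the flow.** A *short history* is a sequence $\rho=(\rho_1,\dots,\rho_{L-1})$, with $\rho_0=\mathbf 0$ and $\rho_L=\mathbf 1$. For $1\le j\le L$ and $0\le v\le n$, let $z^{j,v}$ agree with $\rho_j$ on coordinates $1,\dots,v$ and with $\rho_{j-1}$ on the others. Inserting this slice gives the history

$$\rho^{j,v}=(\rho_1,\dots,\rho_{j-1},\,z^{j,v},\,\rho_j,\dots,\rho_{L-1}).$$

Note that $\rho^{1,0}=(\mathbf 0,\rho)$, $\ \rho^{j,n}=\rho^{j+1,0}$, and $\rho^{L,n}=(\rho,\mathbf 1)$. The histories $\rho^{j,v-1}$ and $\rho^{j,v}$ differ at most in the coordinate $(j,v)$.

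**Construction 9** (sliding flow). Sample $(\mathbf 0,\rho)$ from $\nu^-=\mu(\,\cdot\mid\sigma_1=\mathbf 0)$. Visit the histories $\rho^{j,v}$ in lexicographic order of $(j,v)$, omitting steps that change nothing.

**Theorem 10.** *Under (4), the sliding flow joins the two members of an $\eta$-bracket of $\mu$ and has congestion $3N$. Consequently the Glauber dynamics for $\mu$ has spectral gap at least $\eta/(4N)$.*

For large $L$ and small $\delta,\eta$, the quantity $-(\delta L)^{-1}\log Z$ is close to $E_0$. Theorem 2 then follows by sampling from $\mu$. The details are in Section 4.

## 3 General Approach to Mixing Times

### 3.1 Rapid mixing via a monotone local inequality

*Proof of Theorem 6.* Let $\phi(s)=\operatorname{Cov}(P^sM,M)$. The function $P^sM$ is increasing, so $\phi(s)\ge0$ by FKG. By (3),

$$\phi(s)-\phi(s+1)=\mathcal E(P^sM,M)\ge\alpha\,\phi(s).$$

Since $\phi(0)>0$, this gives $\alpha\le1$ and $\phi(s)\le(1-\alpha)^s\phi(0)$.

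Let $h$ be a nonconstant eigenfunction with eigenvalue $\lambda\ge0$. Scale $h$ so that it changes by at most $1$ along each edge. Then $M+h$ and $M-h$ are increasing, and so is $P^s(M-h)$. By FKG,

$$0\le\operatorname{Cov}\big(M+h,\ P^s(M-h)\big)=\phi(s)-\lambda^s\operatorname{Var}(h),$$

where the two cross terms cancel by reversibility. Hence $\lambda^s\operatorname{Var}(h)\le(1-\alpha)^s\phi(0)$ for all $s$, which forces $\lambda\le1-\alpha$. ∎

### 3.2 The local inequality via transport flow

*Proof of Theorem 8.* Let $f$ be increasing. Telescoping along the random path and using the congestion bound,

$$\nu^+(f)-\nu^-(f)\le\kappa\sum_{\{\xi,\xi'\}}c(\xi,\xi')\,|f(\xi')-f(\xi)|=\kappa\,\mathcal E(f,M).$$

For a lower bound, let $\tilde\mu\propto\mu\, e^{\eta M}$, which is also log-supermodular. FKG for $\mu$ gives $\nu^-(f)\le\mu(f)$, and FKG for $\tilde\mu$ gives $\nu^+(f)\ge\tilde\mu(f)$. The function $e^{\eta M}-\eta M$ is increasing, so one more application of FKG yields

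$$\nu^+(f)-\nu^-(f)\ \ge\ \tilde\mu(f)-\mu(f)=\frac{\operatorname{Cov}(f,e^{\eta M})}{\mu(e^{\eta M})}\ \ge\ \eta e^{-\eta N}\operatorname{Cov}(f,M).$$

The two bounds together give (3). ∎

## 4 Application to Submodular Hamiltonians

Sections 4.1 and 4.2 prove Theorem 10. Sections 4.3 and 4.4 prove Theorem 2, and Section 4.5 proves the corollaries.

### 4.1 Validity of the sliding flow

**Lemma 11.** *For fixed $\rho$, the weights of any two histories $\rho^{j,v}$ are within a factor $e^{0.03}$ of each other. The last point of the sliding flow has law $\nu^+\propto\mu\, e^{\eta M}\mathbf 1[\sigma_L=\mathbf 1]$.*

*Proof.* Let $w'(\rho)$ be given by (5) with $L-1$ in place of $L$, and write $z=z^{j,v}$. Each coordinate of $z$ agrees with $\rho_{j-1}$ or with $\rho_j$, so

$$A(\rho_{j-1},z)\,A(z,\rho_j)=A(\rho_{j-1},\rho_j).$$

The insertion delays the slices $\rho_j,\dots,\rho_{L-1}$ by one step. Therefore

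$$w(\rho^{j,v})=w'(\rho)\exp\Big(-\delta U(z)+\eta j|z|+\eta\sum_{t=j}^{L-1}|\rho_t|\Big). \tag{6}$$

The exponent lies in $[-\delta n,\ \delta n+\eta nL]\subseteq[-0.01,\,0.02]$, which proves the first claim.

At the two ends of the path, (6) gives

$$w(\mathbf 0,\rho)=w'(\rho)\,e^{\eta|\rho|},\qquad w(\rho,\mathbf 1)=w'(\rho)\,e^{-\delta U(\mathbf 1)+\eta nL},$$

where $|\rho|=\sum_{t=1}^{L-1}|\rho_t|$. Since $M(\rho,\mathbf 1)=|\rho|+n$, the weight $w(\mathbf 0,\rho)$ is a constant multiple of $w(\rho,\mathbf 1)\,e^{\eta M(\rho,\mathbf 1)}$. This is the second claim. ∎

The event $\{\sigma_1=\mathbf 0\}$ is decreasing and $\{\sigma_L=\mathbf 1\}$ is increasing. So $(\nu^-,\nu^+)$ is an $\eta$-bracket.

### 4.2 Congestion of the sliding flow

We first show that the conditioning in $\nu^-$ costs little.

**Lemma 12.** $\mu(\sigma_1=\mathbf 0)\ge0.9$.

*Proof.* Let $k(\sigma)=\sum_{t=0}^L\|\sigma_{t+1}-\sigma_t\|_1$ be the number of jumps. Let $\mu^0$ be obtained by dropping the exponential factor from (5). The dropped exponent lies in $[-0.01L,\,0.02L]$, so $\mathbb E_\mu e^k\le e^{0.03L}\,\mathbb E_{\mu^0}e^k$.

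Under $\mu^0$ the $n$ qubits are independent. Qubit $v$ has partition function $Y(\delta g_v)$, where

$$Y(b)=\sum_{i\text{ odd}}\binom{L+1}{i}b^i,\qquad (L+1)b\le Y(b)\le(L+1)b\,e^{bL}.$$

Hence $\mathbb E_{\mu^0}e^k=\prod_vY(e\delta g_v)/Y(\delta g_v)\le\exp(n+e\delta nL)$. By Jensen's inequality and (4),

$$\mathbb E_\mu k\le0.03L+n+e\delta nL\le0.07L.$$

At least $L+1-k(\sigma)$ indices $j\in\{0,\dots,L\}$ satisfy $\sigma_j=\sigma_{j+1}$. So some $j$ has $\mu(\sigma_j=\sigma_{j+1})\ge0.93$. If $j=0$, we are done. Otherwise the histories with $\sigma_j=\sigma_{j+1}$ are exactly the $\rho^{j,n}$, and Lemma 11 gives

$$0.93\le\sum_\rho\mu(\rho^{j,n})\le e^{0.03}\sum_\rho\mu(\rho^{1,0})=e^{0.03}\mu(\sigma_1=\mathbf 0).\qquad∎$$

*Proof of Theorem 10.* Consider an edge $\{\xi,\xi'\}$ that flips the coordinate $(j,v)$. A path can use it only in the step from $\rho^{j,v-1}$ to $\rho^{j,v}$. In that case $\rho$ is recovered by deleting slice $j$ from $\xi$. So at most one path uses the edge, and only once.

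By Lemmas 11 and 12 and by (2), that path has probability

$$\frac{\mu(\rho^{1,0})}{\mu(\sigma_1=\mathbf 0)}\le\frac{e^{0.03}}{0.9}\min\{\mu(\xi),\mu(\xi')\}\le3N\,c(\xi,\xi').$$

Since $\eta N\le0.01$, Theorems 6 and 8 give a gap of at least $\eta e^{-0.01}/(3N)\ge\eta/(4N)$. ∎

### 4.3 Estimating the ground energy

We set up the transfer matrix generally enough to reuse it in Section 5. Let $q\ge2$, $r\ge n$ and $0<\varepsilon\le1$, and put

$$\theta=\frac{\varepsilon}{100},\quad \delta=\frac{\theta}{r^2},\quad a=\frac{\delta\theta}{qr},\quad L=\Big\lceil\frac{n\log(1/a)}{\delta\theta}\Big\rceil,\quad \eta=\frac{\delta\theta}{rL}. \tag{7}$$

**Lemma 13.** *On $(\mathbb R^q)^{\otimes n}$, let $U$ be diagonal with $\|U\|\le r$. Let $B_v$ act on the $v$-th factor and be symmetric and entrywise nonnegative, with $\|B_v\|\le1$. Put*

$$H=U-\sum_vB_v,\quad A=\prod_v(I+\delta B_v),\quad D=e^{-\delta U},\quad T=D^{1/2}AD^{1/2}.$$

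*(a) Every unit vector $\psi$ satisfies $\big|\delta^{-1}\log\langle\psi,T\psi\rangle+\langle\psi,H\psi\rangle\big|\le9\theta$.*

*(b) If all entries of $u,u'$ lie in $[a^n/2,\,2]$, then $\big|(\delta L)^{-1}\log\langle u,T^{L-1}u'\rangle+E_0\big|\le12\theta$.*

*Proof.* (a) Expand $T$ in powers of $\delta$. The norms of the coefficients are at most the coefficients of $e^{2\delta r}$, so $\|T-(I-\delta H)\|\le4\delta^2r^2$. Write $\langle\psi,T\psi\rangle=1+y$. Then $|y|\le2.04\,\delta r$ and $|\log(1+y)-y|\le y^2$. The total error is at most $9\delta^2r^2=9\delta\theta$.

(b) Let $\lambda$ be the largest eigenvalue of $T$. By (a), $|\log\lambda+\delta E_0|\le9\delta\theta$. The matrix $T$ is positive definite and entrywise nonnegative. So the sum of the entries of $T^{L-1}$ lies between $\operatorname{tr}T^{L-1}\ge\lambda^{L-1}$ and $q^n\lambda^{L-1}$. As $q\le1/a$,

$$\big|\log\langle u,T^{L-1}u'\rangle-(L-1)\log\lambda\big|\le2n\log(1/a)+\log4.$$

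Finally, $\delta|E_0|+\log4\le n\log(1/a)\le\delta\theta L$. Adding the errors gives $12\,\delta\theta L$. ∎

Return to (1), with $K=1$, $q=2$ and $r=n$. The parameters (7) satisfy (4). Replace each $g_v$ by $\max\{g_v,\theta/n\}$, which changes $H$ by at most $\theta$ in norm. Until the final error counts, $H$ denotes the modified Hamiltonian. With $B_v=g_vX_v$, the matrix $A$ of Lemma 13 is the one in (5), and its entries lie in $[a^n,1]$.

**Lemma 14.** *The quantity $\Phi=-(\delta L)^{-1}\log Z$ satisfies $|\Phi-E_0|\le13\theta$.*

*Proof.* The drift lies in $[0,\eta nL^2]=[0,\delta\theta L]$, so removing it changes $\Phi$ by at most $\theta$. Without the drift,

$$Z=\langle\mathbf 0|(AD)^LA|\mathbf 1\rangle=\langle u,T^{L-1}u'\rangle,\qquad u=D^{1/2}A|\mathbf 0\rangle,\quad u'=D^{1/2}A|\mathbf 1\rangle.$$

Apply Lemma 13(b). ∎

**The sampler.** Start the Glauber dynamics from the all-zero history, whose weight is at least $a^n$. Since

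$$Z\le e^{\delta nL+\delta\theta L}(1+\delta)^{n(L+1)},$$

this history has probability at least $\exp(-\widetilde O(n^2/\varepsilon))$. Also $4N/\eta=\widetilde O(n^{10}/\varepsilon^6)$. By Theorem 10, we reach any prescribed inverse-polynomial distance from $\mu$ in $\widetilde O(n^{12}/\varepsilon^7)$ steps.

Each step makes two oracle calls. Computing the transition probabilities to polynomially many bits adds an exponentially small error, which we absorb into the sampling error.

*Proof of Theorem 2, part 1.* For $s\in[0,1]$, let $\mu_s$ and $\Phi(s)$ correspond to the submodular function $sU$. Put $\overline U(\sigma)=\frac1L\sum_{t=1}^LU(\sigma_t)\in[-n,n]$. Then $\Phi'(s)=\mathbb E_{\mu_s}\overline U$, and $\Phi'$ is nonincreasing because $\log Z$ is convex in $s$.

Let $m=\lceil(n/\theta)^2\rceil$. For $i=1,\dots,m$, independently draw $\sigma^{(i)}$ within total variation distance $1/(10m)$ of $\mu_{i/m}$. Output

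$$\widehat E=-\sum_vg_v+\frac1m\sum_{i=1}^m\overline U(\sigma^{(i)}).$$

The errors are as follows.

- At $s=0$ the ground energy is $-\sum_vg_v$. Lemma 14 at $s=0$ and at $s=1$ contributes $26\theta$.
- The Riemann sum of the monotone function $\Phi'$ has error at most $2n/m\le\theta$.
- With exact samples, the average has variance at most $n^2/m\le\theta^2$. It deviates from its mean by more than $3\theta$ with probability at most $1/9$.
- The modification of the $g_v$ contributes $\theta$.

The samples can be coupled to exact ones except with probability $1/10$. So the error is at most $31\theta<\varepsilon$ with probability at least $1-\frac19-\frac1{10}>\frac34$. ∎

### 4.4 Sampling a low-energy state

The next lemma is a finite form of the Donsker–Varadhan variational argument [DV75].

**Lemma 15.** *Let $\sigma\sim\mu$, let $t$ be independent and uniform in $[L]$, and let $p$ be the law of $\sigma_t$. Then $\langle\sqrt p,H\sqrt p\rangle\le E_0+25\theta$.*

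*Proof.* Write $t^+=t+1$ for $t<L$, and $L^+=1$. Let $\pi$ be the law of $(\sigma_t,\sigma_{t^+})$. Both marginals of $\pi$ equal $p$. With $\mathsf S$ denoting Shannon entropy, Jensen's inequality gives

$$\log\langle\sqrt p,T\sqrt p\rangle\ge\mathbb E_\pi\log\frac{T(x,y)\sqrt{p(x)p(y)}}{\pi(x,y)}=\mathbb E_\pi\log T(x,y)+\mathsf S(\sigma_{t^+}\mid\sigma_t).$$

Conditioning on $t$ and on earlier slices can only reduce entropy, so

$$L\cdot\mathsf S(\sigma_{t^+}\mid\sigma_t)\ge\sum_{j=1}^{L-1}\mathsf S(\sigma_{j+1}\mid\sigma_1,\dots,\sigma_j)\ge\mathsf S(\sigma)-n\log2.$$

Compared with $w(\sigma)$, the product $\prod_{j=1}^LT(\sigma_j,\sigma_{j^+})$ omits the drift and two boundary factors that are at most $1$. It gains the factor $A(\sigma_L,\sigma_1)\ge a^n$. It is therefore at least $w(\sigma)\,a^ne^{-\delta\theta L}$.

Since $\mathbb E\log w(\sigma)+\mathsf S(\sigma)=\log Z$, we obtain

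$$L\log\langle\sqrt p,T\sqrt p\rangle\ge\log Z-n\log(2/a)-\delta\theta L\ge\log Z-3\delta\theta L.$$

Lemma 13(a) gives $\langle\sqrt p,H\sqrt p\rangle\le\Phi+12\theta$, and Lemma 14 finishes the proof. ∎

*Proof of Theorem 2, part 2.* Sample $\sigma$ within distance $\zeta=\theta^2/(32n^2)$ of $\mu$, and output a uniformly random slice. Its law $p'$ satisfies $\|\sqrt{p'}-\sqrt p\|^2\le2\zeta$. As $\|H\|\le2n$, the two energies differ by at most $4n\sqrt{2\zeta}=\theta$. Undoing the modification of the $g_v$ costs $2\theta$. The excess energy is at most $28\theta<\varepsilon$. ∎

### 4.5 The dichotomy and hard constraints

*Proof of Corollary 3.* Submodularity is preserved by nonnegative combinations and by adding linear terms, so Theorem 2 gives the first claim.

Every instance can be brought to the form (1), which is stoquastic. The local Hamiltonian problem for stoquastic Hamiltonians is in StoqMA [BBT06].

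For hardness we use the theorem of [PM17] that the problem is StoqMA-hard for nonnegative combinations of terms $Z_uZ_v$ plus one-qubit terms. Suppose $\varphi\in\mathcal F$ is not submodular. Then fixing all but two of its arguments suitably gives $Jx_ux_v$ plus an affine function, with $J>0$.

Realize the fixed arguments by ancillas that have no transverse field and a large, polynomially bounded longitudinal field. Their $Z$ operators commute with the Hamiltonian, so a ground state has the prescribed ancilla values. One-qubit terms cancel the affine part. This realizes every positive multiple of $Z_uZ_v$, up to a known additive constant. ∎

*Proof of Corollary 4.* Normalize $U(\mathbf 0)=0$, so that the constrained ground energy satisfies $E_0\le0$. We use the standard extension from a lattice of sets to the whole cube (see [Sch00]). Let $\bar x$ be the down-closure of $x$, and put

$$\widetilde U(x)=U(\bar x)+R\,(|\bar x|-|x|),\qquad R=2Kn+2(Kn)^2/\varepsilon.$$

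On down-sets, $U+R|\cdot|$ is increasing and submodular. Moreover, $\overline{x\vee y}=\bar x\vee\bar y$ and $\overline{x\wedge y}\le\bar x\wedge\bar y$. Hence $\widetilde U$ is submodular on the cube, and the corresponding Hamiltonian $\widetilde H$ is $O(Rn)$-bounded.

The compression of $\widetilde H$ to down-sets is the constrained Hamiltonian, so the ground energy of $\widetilde H$ is at most $E_0$. Conversely, split a unit vector as $\psi_1+\psi_2$, with $\psi_1$ supported on down-sets and $\psi_2$ on the other strings. On the latter, $\widetilde U\ge R-Kn$. So the energy of the vector is at least

$$E_0\|\psi_1\|^2+(R-2Kn)\|\psi_2\|^2-2Kn\|\psi_2\|\ \ge\ E_0-\frac{(Kn)^2}{R-2Kn}=E_0-\frac\varepsilon2.$$

Apply Theorem 2 to $\widetilde H$ with accuracy $\varepsilon/2$. ∎

## 5 Ground Energy of the Quantum Potts Ferromagnet

Fix $q\ge2$ and a simple graph $(V,E)$ with $n$ vertices. On $(\mathbb C^q)^{\otimes V}$, let $\Delta_e$ project onto the colourings in which the ends of $e$ agree. Let $\Pi_v$ project the spin at $v$ onto the uniform superposition. The quantum Potts ferromagnet is

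$$H=-\sum_{e\in E}J_e\Delta_e-\sum_{v\in V}g_v\Pi_v,\qquad 0\le J_e,g_v\le K.$$

For $q\ge3$, its partition function is #BIS-hard to approximate even at $g=0$ [GJ12].

**Theorem 16.** *For every fixed $q$, a randomized algorithm estimates the ground energy of $H$ within $\varepsilon\le K$, with probability at least $3/4$, in time $\mathrm{poly}(n,K/\varepsilon)$.*

Here the monotone variables are the bonds of the random-cluster representation [FK72]. Rescale so that $K=1$. Put $r=n+|E|$, and choose parameters by (7). Raise every coefficient to at least $\theta/r$, which changes $H$ by at most $\theta$ in norm.

A history is now $\omega=(\omega_1,\dots,\omega_L)$ with $\omega_t\in\{0,1\}^{E\cup V}$, so $N=rL$. It defines a graph on $\{0,\dots,L\}\times V$:

- if $\omega_t(uv)=1$, join $(t-1,u)$ to $(t-1,v)$;
- if $\omega_t(v)=1$, join $(t-1,v)$ to $(t,v)$.

A *bridge* is a coordinate with $\omega_t(e)=1$, and a *cut* is a coordinate with $\omega_t(v)=0$. Both are called *marks*, and $\circ$ denotes the slice with no marks. Let $C(\omega)$ count the components that miss layer $L$. Define

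$$w(\omega)=q^{C(\omega)}\prod_{\text{bridges }(t,e)}\delta J_e\prod_{\text{cuts }(t,v)}\frac{\delta g_v}{q}\cdot\exp\Big(\eta\sum_{t=1}^Lt|\omega_t|\Big).$$

The function $C$ is supermodular, so $\mu=w/Z$ is log-supermodular.

**Lemma 17.** *For all $J_e,g_v\in(0,1]$, the Glauber dynamics for $\mu$ has spectral gap at least $\eta/(6N)$.*

*Proof.* Adding a mark multiplies the weight by at most $2\delta$. Since $(1+2\delta)^r\le e^{0.02}$, we have the following bound.

> $(\ast)$ The histories obtained from $\xi$ by adding zero or more marks to one given slice have total probability at most $e^{0.02}\mu(\xi)$.

*The bracket.* Let $\mathcal D$ be the event that slice $1$ has no bridges, and $\mathcal I$ the event that slice $L$ has no cuts. They are decreasing and increasing, respectively, and by $(\ast)$ each has probability at least $e^{-0.02}$. The corresponding $\eta$-bracket therefore satisfies $\nu^-\le e^{0.02}\mu$ and $\nu^+\le e^{0.03}\mu$.

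Write $\omega=(\omega_1,\rho)$ under $\nu^-$ and $\omega'=(\rho',\omega'_L)$ under $\nu^+$. Compute $C$ for the short histories $\rho,\rho'$ with $L-1$ slices. On $\mathcal D$, the count $C(\omega)$ equals $C(\rho)$ plus the number of cuts in $\omega_1$. On $\mathcal I$, we have $C(\omega')=C(\rho')$.

In both cases the short history carries the exponential factor $\exp(\eta\sum_t(t+1)|\rho_t|)$. So $\rho$ and $\rho'$ have the same law, and we couple $\omega$ and $\omega'$ so that $\rho=\rho'$.

*The flow.* Go from $\omega$ to $\omega'$ in three phases, treating coordinates in a fixed order with edges before vertices.

1. Delete the marks of slice $1$, reaching $(\circ,\rho)$.
2. For $j=1,\dots,L-1$, move the marks of slice $j+1$ to slice $j$ one at a time, each by a deletion followed by an insertion. This reaches $(\rho,\circ)$.
3. Insert the marks of $\omega'_L$.

A completed move in phase 2 preserves $C$. Indeed, while the bridges move, slice $j$ has no cuts, so layers $j-1$ and $j$ are joined at every vertex. While the cuts move, layer $j$ has no bridges, so moving a cut only reattaches the vertex $(j,v)$ to its other vertical neighbour.

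Each completed move changes the drift by $\pm\eta$. Thus every history between moves has weight within a factor $e^{\eta N}\le e^{0.01}$ of $w(\circ,\rho)$.

*The congestion.* Fix an edge $\{\xi,\xi'\}$, where $\xi$ has the extra mark. Then $\mu(\xi)\le\mu(\xi')$. This mark can be deleted at only one place in the schedule, and inserted at only one place. At each such place, the edge is used with probability at most $e^{0.05}\mu(\xi)$:

- In phase 1, the path starts at $\xi$ with possibly more marks in slice $1$. Apply $(\ast)$ and the bound on $\nu^-$.
- In phase 3, the path ends at $\xi$ with possibly more marks in slice $L$. Apply $(\ast)$ and the bound on $\nu^+$.
- In phase 2, $\xi$ determines $\rho$, by merging the marks of slices $j$ and $j+1$. This $\rho$ has probability at most $e^{0.04}\mu(\circ,\rho)\le e^{0.05}\mu(\xi)$.

By (2), the flow has congestion $5N$. Theorems 6 and 8 give the claim. ∎

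*Proof of Theorem 16.* Apply Lemma 13 with $B_v=g_v\Pi_v$ and the diagonal operator

$$U'=-\delta^{-1}\sum_e\log(1+\delta J_e)\,\Delta_e,$$

which is within $\theta$ in norm of $-\sum_eJ_e\Delta_e$. Then $D=\prod_e(I+\delta J_e\Delta_e)$.

Expanding the products in $D$ and $A$ and summing over colours shows that the drift-free partition function is

$$\sum_x\langle x|(DA)^L|1,\dots,1\rangle=\langle u,T^{L-1}u'\rangle,\qquad u=D^{1/2}\sum_x|x\rangle,\quad u'=D^{1/2}A|1,\dots,1\rangle.$$

Both vectors have entries in $[a^n/2,\,2]$. The drift lies in $[0,\delta\theta L]$. Hence $|(\delta L)^{-1}\log Z+E_0|\le14\theta$.

Let $Z_s$ be the partition function with couplings $sJ$, for $s_0=\theta/r\le s\le1$. The same estimate holds for each $s$. At $s=s_0$ the ground energy is within $\theta$ of $-\sum_vg_v$.

As a function of $\log s$, the quantity $\log Z_s$ is convex. Its derivative is the expected number of bridges, which lies in $[0,N]$. Every history has probability at least $e^{-\mathrm{poly}(n,1/\varepsilon)}$, so Lemma 17 gives a polynomial-time sampler for each $s$.

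As in Section 4.3, form a Riemann sum in $\log s$, with one sample at each of polynomially many grid points. It estimates $\log(Z_1/Z_{s_0})$ within $\delta\theta L$ with probability at least $3/4$. The resulting estimate of $E_0$ has error at most $31\theta<\varepsilon$. ∎

## 6 Related Work and Future Directions

The transport flows and the two-step plan of the proof are due to [CFJ+25]. Theorem 6 is close in spirit to Nacu's observation that the second eigenvalue of a monotone chain has an increasing eigenfunction [Nac03].

That boundary conditions can remove a bottleneck between phases is familiar from the planar Ising model. There, mixing with plus boundary was shown to be quasi-polynomial in [LMST13] and recently polynomial in [GG26], in both cases through the study of an interface. A moving front also explains threshold saturation in spatially coupled codes [KRU11]. Our argument needs no geometric description of the interface. It relies instead on the fact that a time slice can be repeated almost for free.

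Our results do not approximate $\operatorname{tr}e^{-\beta H}$, and they leave the complexity of #BIS open. The trace corresponds to periodic time, where a shift preserves the distribution and so yields no bracket.

We have not optimized the running time, which is $\widetilde O(n^{14}(K/\varepsilon)^9)$ Glauber steps for part 1 of Theorem 2. A continuous-time chain should do much better. It would also be interesting to know whether the dependence on $K/\varepsilon$ can be made polylogarithmic, as it is for classical submodular minimization.

## References

- [BBT06] S. Bravyi, A. Bessen, B. Terhal. Merlin–Arthur games and stoquastic complexity. arXiv:quant-ph/0611021.
- [BG17] S. Bravyi, D. Gosset. Polynomial-time classical simulation of quantum ferromagnets. *Phys. Rev. Lett.* 119, 2017.
- [BH17] S. Bravyi, M. Hastings. On complexity of the quantum Ising model. *Comm. Math. Phys.* 349, 2017.
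- [Bra15] S. Bravyi. Monte Carlo simulation of stoquastic Hamiltonians. *Quantum Inf. Comput.* 15, 2015.
- [CCJK06] D. Cohen, M. Cooper, P. Jeavons, A. Krokhin. The complexity of soft constraint satisfaction. *Artif. Intell.* 170, 2006.
- [CFJ+25] X. Chen, W. Feng, Z. Ju, T. Miao, Y. Yin, X. Zhang. Faster mixing of the Jerrum–Sinclair chain. arXiv:2504.02740.
- [CL26] X. Chen, K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724.
- [DGGJ04] M. Dyer, L. A. Goldberg, C. Greenhill, M. Jerrum. The relative complexity of approximate counting problems. *Algorithmica* 38, 2004.
- [DV75] M. Donsker, S. R. S. Varadhan. On a variational formula for the principal eigenvalue for operators with maximum principle. *Proc. Natl. Acad. Sci. USA* 72, 1975.
- [FK72] C. Fortuin, P. Kasteleyn. On the random-cluster model I. *Physica* 57, 1972.
- [FKG71] C. Fortuin, P. Kasteleyn, J. Ginibre. Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.* 22, 1971.
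- [GG26] S. Ganguly, R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.
- [GJ07] L. A. Goldberg, M. Jerrum. The complexity of ferromagnetic Ising with local fields. *Combin. Probab. Comput.* 16, 2007.
- [GJ12] L. A. Goldberg, M. Jerrum. Approximating the partition function of the ferromagnetic Potts model. *J. ACM* 59, 2012.
- [GLS81] M. Grötschel, L. Lovász, A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. *Combinatorica* 1, 1981.
- [JS93] M. Jerrum, A. Sinclair. Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* 22, 1993.
- [KRU11] S. Kudekar, T. Richardson, R. Urbanke. Threshold saturation via spatial coupling. *IEEE Trans. Inform. Theory* 57, 2011.
- [LMST13] E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli. Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality. *J. Eur. Math. Soc.* 15, 2013.
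- [LP17] D. Levin, Y. Peres. *Markov Chains and Mixing Times*, 2nd ed. AMS, 2017.
- [Nac03] Ş. Nacu. Glauber dynamics on the cycle is monotone. *Probab. Theory Related Fields* 127, 2003.
- [PM17] S. Piddock, A. Montanaro. The complexity of antiferromagnetic interactions and 2D lattices. *Quantum Inf. Comput.* 17, 2017.
- [Sch00] A. Schrijver. A combinatorial algorithm minimizing submodular functions in strongly polynomial time. *J. Combin. Theory Ser. B* 80, 2000.
- [Suz76] M. Suzuki. Relationship between $d$-dimensional quantal spin systems and $(d+1)$-dimensional Ising systems. *Prog. Theor. Phys.* 56, 1976.
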